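\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\veps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\pa}{\partial}
\newcommand{\ol}{\overline}
\newcommand{\ddt}{\frac{\rm d}{{\rm d}t}}
\newcommand{\sr}{\sqrt{\rho}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks

\begin{document}

\title{\textsc{\Large\textbf{Effective velocity and global solutions with large data for compressible fluids with odd viscosity}}}
\author{Claude}
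\date{Autonomous unpublished manuscript}
\maketitle

\subsubsection*{Abstract}
{\footnotesize
We study the two-dimensional compressible Euler equations with an odd viscosity tensor, on the torus, with no dissipation and no capillarity. For every adiabatic exponent $\gamma>1$ and for data of arbitrary size with bounded potential vorticity, we construct global weak solutions which conserve the energy. If the datum is smooth, the density stays in $H^2$ and the momentum in $H^1$ for all times, so that neither shocks nor implosions occur. The solution is then smooth, and unique in the class of weak solutions considered here, up to the first time at which the density vanishes. Hence the formation of vacuum is the only way in which a classical solution can break down, and the flow can be continued past it. The proof uses the effective velocity to rewrite the system as a Pauli equation coupled with a transport equation. It rests on the fact that the weighted velocity $\sr\,u$ obeys the same Pauli equation as the wave function, up to terms which contain no derivative of the potential vorticity.
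}

\paragraph*{\small 2020 Mathematics Subject Classification:}{\footnotesize 35Q35 (primary); 35Q55, 35B65, 76N10 (secondary).}

\paragraph*{\small Keywords:}{\footnotesize compressible fluids; odd viscosity; effective velocity; potential vorticity; global existence; vacuum.}

\section{Introduction}

A compressible fluid without dissipation is expected to become singular. Smooth solutions of the Euler equations steepen into shocks \cite{Sid,LS} and may even implode \cite{MRRS}, and the usual remedy is a viscosity which turns kinetic energy into heat. In the plane, however, there is a viscosity which dissipates nothing. As Avron observed \cite{Avron}, once parity is broken, isotropy allows a stress which is rotated with respect to the strain. This \emph{odd}, or \emph{Hall}, viscosity appears in quantum Hall fluids, magnetised plasmas and chiral active matter. We show that such a stress is enough, by itself, to rule out shocks and implosions and to give a global theory for large data.

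\subsection{The system of equations}

We consider the model of Abanov, Can, Ganeshan and Monteiro \cite{ACGM} on the torus $\T^2=(\R/2\pi\mathbb Z)^2$. The density $\rho\geq0$ and the velocity $u\in\R^2$ satisfy
\begin{equation}\label{eq:odd}
\left\{\begin{aligned}
&\pa_t\rho+\dv(\rho u)=0\\
&\pa_t(\rho u)+\dv(\rho u\otimes u)+\nabla P(\rho)+\nu_0\dv\Big(\rho\big(\nabla u^\perp+\nabla^\perp u\big)\Big)+f_0\,\rho u^\perp=0 .
\end{aligned}\right.
\end{equation}
Here $\nu_0\neq0$ is the kinematic odd viscosity. The constant $f_0\in\R$, which may vanish, is a Coriolis parameter or an external magnetic field. The pressure, the internal energy and the enthalpy are
\[
P(\rho)=\kappa\rho^\gamma,\qquad F(\rho)=\frac{\kappa\rho^\gamma}{\gamma-1},\qquad h=F',\qquad\text{with }\ \kappa>0,\ \ \gamma>1 .
\]
For $\gamma=2$, this is a nonlinear version of the rotating shallow water model used in the study of topological waves \cite{TDV}.

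The odd stress does no work, so smooth solutions conserve the same energy as in the Euler equations,
\[
\mc E=\int_{\T^2}\Big(\tfrac12\rho|u|^2+F(\rho)\Big){\rm d}x .
\]
This quantity controls no derivative. It gives no compactness for the convective term or the pressure, and it does not even give a meaning to the odd stress.

\subsection{Previous results}

The mathematical theory has so far concerned the \emph{incompressible} version of \eqref{eq:odd}, with variable density. Fanelli, Granero-Belinch\'on and Scrobogna \cite{FGS} proved local well-posedness in Sobolev spaces for a reduced tensor, and met the field $V_{\rm eff}=u-\nu_0\nabla^\perp\log\rho$. Fanelli and Vasseur \cite{FV} treated the full tensor. They found a structure of Bresch--Desjardins type \cite{BD} for $W_{\rm eff}=u-2\nu_0\nabla^\perp\log\rho$, derived an Els\"asser formulation, and obtained local well-posedness in Besov spaces with a lower bound for the lifespan. Pageard \cite{Pag} extended the local theory to general viscosity laws, and Zimmermann \cite{Zim} constructed weak solutions in the presence of a shear viscosity. The constraint $\dv u=0$ is essential in these works, as is stressed in \cite{FV}.

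We know of no existence theorem for the compressible system \eqref{eq:odd}, even local in time. On the formal level, it was shown in \cite{ACGM} that a potential vorticity built from $V_{\rm eff}$ is transported by the flow. When this quantity is \emph{constant}, Stone \cite{Stone} and Abanov \cite{Ab} related Hall hydrodynamics to Chern--Simons theories through the Madelung transform; the odd stress is obtained in \cite{Ab}. The idea of encoding vorticity in a gauge potential of the Schr\"odinger equation goes back to Takabayasi \cite{Tak} and Sch\"onberg \cite{Sch}.

The closest rigorous results concern quantum and capillary fluids. Antonelli and Marcati \cite{AM} constructed global finite energy solutions of quantum hydrodynamics from solutions of a nonlinear Schr\"odinger equation; these flows are irrotational. For Euler--Korteweg flows with vorticity, see \cite{BDD} for local well-posedness, \cite{Aud} for the lifespan of small solutions and \cite{DFM} for solutions obtained by convex integration. The Cauchy problem for the Chern--Simons--Schr\"odinger equation, whose coupling is a constant, is studied in \cite{BBS,Lim}.

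\subsection{Contents of the paper}

We prove three facts about \eqref{eq:odd}, with no assumption of smallness or symmetry and for all $\gamma>1$.
\begin{itemize}
\item Vacuum-free data of finite energy, with $\sqrt{\rho_0}\in H^1$ and bounded potential vorticity, give rise to global weak solutions which conserve the energy.
\item The regularity $\rho\in H^2$, $\rho u\in H^1$ is propagated for all times, even after vacuum has appeared.
\item For smooth data, the solution is smooth and unique exactly as long as the density stays positive.
\end{itemize}
The precise statements are Theorems \ref{th:global} and \ref{th:classical}.

In the compressible case the useful effective velocity is $V_{\rm eff}$. It allows us to describe the fluid by a wave function $\phi$ in a magnetic field $q|\phi|^2-f_0$, where $q$ is the potential vorticity. The difficulty is that $q$ is transported by a velocity which is singular at the zeros of $\phi$. Thus nothing beyond an $L^\infty$ bound is available for $q$, while $q$ enters the equation for $\phi$ as a potential, which we cannot afford to differentiate.

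We overcome this by an algebraic property of the odd stress. The operator acting on $\phi$ factorises as $D_+D_-$, and $D_-\phi$ is $\sr\,u$ up to a phase. When $D_-$ is applied to the equation, the two commutators cancel each other. The factorisation is the self-duality of Jackiw and Pi \cite{JP}, and for constant $q$ the commutation is a form of the covariant conjugation identities of Kim, Kwon and Oh \cite{KKO}. The point here is that it survives for an arbitrary transported $q$. We also borrow the polar factorisation of \cite{AM}, the short-time Strichartz estimates of Burq, G\'erard and Tzvetkov \cite{BGT}, the use of time derivatives and modified energies as in \cite{Kato,OV}, and the relative entropy method, for which \cite{BGL} is a close precedent.

We do not prove uniqueness after the formation of vacuum. Our method also says nothing about the global behaviour of the incompressible system of \cite{FV}.

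\medbreak
The paper is organised as follows. In Section \ref{s:reform} we reformulate the equations and state the main results. Section \ref{s:apriori} contains the \textsl{a priori} estimates, and Section \ref{s:proofs} the proofs of the theorems. The analytic tools are gathered in the appendix.

\subsection*{Notation}

We set $z^\perp=(-z_2,z_1)$, $\nabla^\perp=(-\pa_2,\pa_1)$ and $\curl z=\pa_1z_2-\pa_2z_1$. Our conventions for matrices are $(\nabla u)_{jk}=\pa_ju_k$, $(\nabla^\perp u)_{jk}=\nabla^\perp_ju_k$ and $(\dv M)_k=\sum_j\pa_jM_{jk}$. For a vector, or a vector of operators, we write $z_\pm=z_1\pm iz_2$. A real vector $z$ is determined by $z_-$, and
\[
(z^\perp)_-=-iz_-,\qquad \pa_+z_-=\dv z-i\curl z .
\]
The symbols $\|\cdot\|$ and $\langle g_1,g_2\rangle=\int g_1\ol{g_2}$ denote the norm and the scalar product of $L^2(\T^2)$. Note that $\|\pa_\pm g\|=\|\nabla g\|$. The operator $\Delta^{-1}$ annihilates constants, and $L^p_T(X)$ stands for $L^p([0,T];X)$.

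\section{Reformulation and main results}\label{s:reform}

\subsection{Role of the effective velocity}

Let $(\rho,u)$ be a smooth solution with $\rho>0$, and set $\omega=\curl u$, $d=\dv u$. Expanding the derivatives, and using the mass equation in the second line, we find
\begin{align*}
\dv\big(\rho(\nabla u^\perp+\nabla^\perp u)\big)&=-2\nabla^\perp\rho\cdot\nabla u-\nabla(\rho\omega)+\nabla^\perp(\rho d),\\
\rho\,(\pa_t+u\cdot\nabla)\nabla^\perp\log\rho&=\nabla^\perp\rho\cdot\nabla u-\nabla^\perp(\rho d).
\end{align*}
The terms containing $d$ cancel in the equation for $V=V_{\rm eff}=u-\nu_0\nabla^\perp\log\rho$, which reads
\[
\rho\,(\pa_t+u\cdot\nabla)V+\nabla P+f_0\rho u^\perp=\nu_0\nabla^\perp\rho\cdot\nabla u+\nu_0\nabla(\rho\omega).
\]
Define the \emph{potential vorticity}
\begin{equation}\label{eq:q}
q=\frac{\curl V+f_0}{\rho}=\frac{\omega-\nu_0\Delta\log\rho+f_0}{\rho}.
\end{equation}
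We use the identity $z\cdot\nabla y=\sum_kz_k\nabla y_k+(\curl y)z^\perp$ with $(z,y)=(u-V,u)$ and with $(z,y)=(u,V)$. This gives
\begin{equation}\label{eq:V}
\pa_tV+q\rho u^\perp+\nabla\Big(\frac{|V|^2}{2}+h(\rho)-\nu_0\curl V-2\nu_0^2\frac{\Delta\sr}{\sr}\Big)=0 .
\end{equation}
Taking the curl, we recover the law $\pa_tq+u\cdot\nabla q=0$ of \cite{ACGM}. In addition, an integration by parts yields
\[
\int\rho|V|^2+4\nu_0^2\int|\nabla\sr|^2=\int\rho|u|^2+2\nu_0\int(q\rho-f_0)\rho .
\]
If $q$ is bounded, the last term can be absorbed thanks to the pressure (see Proposition \ref{p:H1}). Thus $\sr$ is bounded in $H^1$, as in the theory of Bresch and Desjardins, although there is no dissipation.

This bound gives a meaning to the equations in the presence of vacuum. Set
\[
\Lambda=\sr\,u,\qquad m=\sr\,\Lambda,\qquad \mathbb G_{jk}=\pa_jm_k-2\Lambda_k\,\pa_j\sr ,
\]
so that $\mathbb G=\rho\nabla u$ for smooth flows. We have $\nabla u^\perp+\nabla^\perp u=\mc O(\nabla u)$, where
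\[
\mc O(M)=\begin{pmatrix}-M_{12}-M_{21}&M_{11}-M_{22}\\ M_{11}-M_{22}&M_{12}+M_{21}\end{pmatrix}
\qquad\text{satisfies}\qquad \mc O(M):M'=-\mc O(M'):M .
\]
The equations then become
\begin{equation}\label{eq:weak}
\left\{\begin{aligned}
&\pa_t\rho+\dv m=0,\qquad\quad \pa_t(\rho q)+\dv(qm)=0,\\
&\pa_tm+\dv(\Lambda\otimes\Lambda)+\nabla P(\rho)+\nu_0\dv\mc O(\mathbb G)+f_0m^\perp=0,
\end{aligned}\right.
\end{equation}
and \eqref{eq:q}, multiplied by $\rho^2$, becomes
\begin{equation}\label{eq:pv}
\curl m-2\Lambda\cdot\nabla^\perp\sr-\nu_0\big(\Delta\rho-4|\nabla\sr|^2\big)=(q\rho-f_0)\rho .
\end{equation}

\subsection{The reformulated system}\label{ss:pauli}

Exchanging the two coordinates changes the signs of $\nu_0$ and $f_0$. For $\nu_0>0$, passing to the time $2\nu_0t$ and the velocity $u/(2\nu_0)$ replaces $(\nu_0,\kappa,f_0)$ by $\big(\frac12,\frac{\kappa}{4\nu_0^2},\frac{f_0}{2\nu_0}\big)$. So \emph{in all the computations which follow we take $\nu_0=1/2$}.

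Given a real vector field $A$ and a real function $\alpha$, define
\[
D_j=\pa_j+iA_j,\quad D_t=\pa_t+i\alpha,\quad B=\curl A,\quad E=\pa_tA-\nabla\alpha,\quad \mc L=iD_t+\tfrac12D_+D_- .
\]
The adjoint of $D_+$ is $-D_-$, and $\pa_\pm(\ol{g_1}g_2)=\ol{D_\mp g_1}\,g_2+\ol{g_1}D_\pm g_2$. Since $[D_1,D_2]=iB$ and $[D_t,D_j]=iE_j$, we have
\begin{equation}\label{eq:comm}
D_+D_-=D_1^2+D_2^2+B=D_-D_++2B,\qquad D_tD_-=D_-D_t+iE_- .
\end{equation}
Consequently, every smooth complex function $g$ satisfies
\begin{equation}\label{eq:key}
\mc LD_-g=D_-\mc Lg+BD_-g-E_-g
\qquad\text{and}\qquad
\frac12\ddt\|g\|^2=\im\langle\mc Lg,g\rangle .
\end{equation}

With a complex function $\phi$ we associate $\psi$, $\rho$, $\Lambda$ and $m=\sr\Lambda$ by
\begin{equation}\label{eq:mad}
\psi=D_-\phi,\qquad\rho=|\phi|^2,\qquad\Lambda_-=-i\ol\sigma\psi,\qquad m_-=-i\ol\phi\psi ,
\end{equation}
where $\sigma=\phi/|\phi|$ if $\phi\neq0$, and $\sigma=1$ otherwise. The next lemma is a variant of the polar factorisation of \cite{AM}.

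\begin{lemma}\label{l:polar}
If $\phi\in H^1$ and $A\in L^\infty$, then almost everywhere
\begin{equation}\label{eq:polar}
\ol\sigma D\phi=\nabla\sr+i\big(\Lambda-\nabla^\perp\sr\big),\qquad \ol{D_+\phi}\;\psi=\Lambda_-^2+2i\Lambda_-\pa_-\sr .
\end{equation}
The map $(\phi,A)\mapsto(\sr,\Lambda)$ is continuous from $H^1\times L^\infty$ to $H^1\times L^2$.
\end{lemma}

\begin{proof}
We have $\re(\ol\sigma D\phi)=\nabla|\phi|$, and $D\phi=0$ almost everywhere on $\{\phi=0\}$. Write $\ol\sigma D\phi=\nabla\sr+iy$ with $y$ real. Then $\Lambda_-=y_--i\pa_-\sr$, which is the first identity. It implies $\sigma\ol{D_+\phi}=2\pa_-\sr-i\Lambda_-$, and multiplying by $\ol\sigma\psi=i\Lambda_-$ gives the second one. Finally, let $(\phi_n,A_n)\to(\phi,A)$. Along a subsequence, $\sigma_n\to\sigma$ almost everywhere on $\{\phi\neq0\}$, so $(\ol\sigma_n-\ol\sigma)D\phi\to0$ in $L^2$ by dominated convergence. The continuity follows.
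\end{proof}

If $\phi=\sr\,e^{i\theta}$ and $V=\nabla\theta+A$, the mass equation and \eqref{eq:V} follow formally from $\mc L\phi=h(\rho)\phi$, $B=q\rho-f_0$ and $E=-qm^\perp$. The velocity $m/\rho$ which transports $q$ is singular in vacuum. We regularise it in a way which respects the conservation laws. For $\veps\in\,]0,1]$, we consider
\begin{equation}\label{eq:S}
\left\{\begin{aligned}
&\mc L\phi=h(r)\phi,\qquad \pa_tq+w\cdot\nabla q=0,\qquad\text{where }\ r=\rho+\veps,\ \ w=m/r,\\
&B=qr-f_0,\qquad E=-qm^\perp,\qquad \dv A=0,\qquad \textstyle\int\alpha=0 .
\end{aligned}\right.
\end{equation}
The second line determines the potentials: denoting by $a(t)$ the mean value of $A$,
\begin{equation}\label{eq:pot}
A=a(t)+\nabla^\perp\Delta^{-1}B,\qquad a'(t)=\frac1{4\pi^2}\int E,\qquad\alpha=-\Delta^{-1}\dv E .
\end{equation}
A datum for \eqref{eq:S} is a triplet $(\phi_0,q_0,a_0)$ such that $q_0(|\phi_0|^2+\veps)-f_0$ has zero mean.

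\begin{lemma}\label{l:id}
Let $(\phi,q,A,\alpha)$ be a smooth solution of \eqref{eq:S}, and set $\lambda=\veps q-f_0$. Then
\begin{equation}\label{eq:psi}
\mc L\psi=G:=D_-\big(h(r)\phi\big)+\lambda\psi .
\end{equation}
Moreover, $\pa_t\rho+\dv m=0$, $\ \pa_t(rq)+\dv(qm)=0$ and
\begin{equation}\label{eq:mom}
\pa_tm+\dv(\Lambda\otimes\Lambda)+\nabla\big(P(r)-\veps h(r)\big)+\tfrac12\dv\mc O(\mathbb G)=\lambda m^\perp .
\end{equation}
Relation \eqref{eq:pv} holds with right-hand side $(qr-f_0)\rho$. The quantities
\[
\int\rho,\qquad\int\Big(\tfrac12|\psi|^2+F(r)\Big),\qquad\int rq^2,\qquad\|q\|_{L^\infty}
\]
are constant in time.
\end{lemma}

\begin{proof}
We write $h$ for $h(r)$. We have $E_-=iqm_-=q\ol\phi\psi$, hence $E_-\phi=q\rho\psi$. Since $B-q\rho=\lambda$, equation \eqref{eq:psi} is \eqref{eq:key} with $g=\phi$. This is the cancellation announced in the introduction.

Applying $\pa_+$ to $\ol\phi\psi=im_-$, we get
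\begin{equation}\label{eq:aux}
\ol\phi D_+\psi=i\dv m+\curl m-|\psi|^2 .
\end{equation}
As $h$ is real, $\pa_t\rho=2\re(\ol\phi D_t\phi)=-\im(\ol\phi D_+\psi)=-\dv m$. Hence $\pa_tr+\dv(rw)=0$, which gives the assertions on $\int\rho$ and on $q$. By \eqref{eq:comm}, the real part of \eqref{eq:aux} is
\[
\tfrac12\Delta\rho-|D\phi|^2+B\rho=\curl m-|\Lambda|^2 .
\]
Together with $|D\phi|^2=|\nabla\sr|^2+|\Lambda-\nabla^\perp\sr|^2$, this yields the stated form of \eqref{eq:pv}.

Next, the equations for $\phi$ and $\psi$ give
\begin{align*}
\pa_tm_-&=\ol{(iD_t\phi)}\,\psi-\ol\phi\,(iD_t\psi)
=\tfrac12\big(\ol\phi D_+D_-\psi-\ol{D_+\psi}\,\psi\big)-\rho\,\pa_-h-i\lambda m_-\\
&=\tfrac12\pa_+\big(\ol\phi D_-\psi\big)-\tfrac12\pa_-|\psi|^2-\rho\,\pa_-h-i\lambda m_- .
\end{align*}
By \eqref{eq:polar}, we have $\ol\phi D_-\psi=i\pa_-m_--\ol{D_+\phi}\,\psi=i(\pa_-m_--2\Lambda_-\pa_-\sr)-\Lambda_-^2$. On the other hand, $\rho\nabla h=\nabla(P(r)-\veps h)$ and
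\[
\big(\dv(\Lambda\otimes\Lambda)\big)_-=\tfrac12\pa_+\Lambda_-^2+\tfrac12\pa_-|\Lambda|^2,\qquad
\big(\dv\mc O(\mathbb G)\big)_-=-i\pa_+\big(\pa_-m_--2\Lambda_-\pa_-\sr\big).
\]
This proves \eqref{eq:mom}. Finally,
\[
\frac12\ddt\|\psi\|^2=\im\langle G,\psi\rangle=\im\int\phi\ol\psi\,\pa_-h=-\int m\cdot\nabla h=-\ddt\int F(r).\qedhere
\]
\end{proof}

\subsection{Global existence and lifespan of classical solutions}

In the statements below, $\nu_0\neq0$, $\kappa>0$, $\gamma>1$ and $f_0\in\R$ are arbitrary. Given $(\rho_0,u_0)$, we define $q_0$ by \eqref{eq:q}, in the sense of distributions.

\begin{defi}\label{d:weak}
A \emph{finite energy solution} of \eqref{eq:odd} on $[0,T]$ is a triplet $(\rho,\Lambda,q)$ with $\rho\geq0$, $\sr\in L^\infty_T(H^1)$, $\Lambda\in L^\infty_T(L^2)$ and $q\in L^\infty_T(L^\infty)$, such that:
\begin{enumerate}[(a)]
\item equations \eqref{eq:weak} and \eqref{eq:pv} hold in the sense of distributions, with initial values $\rho_0$, $\rho_0q_0$ and $\rho_0u_0$ for $\rho$, $\rho q$ and $m$;
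\item for almost every $t$, the quantities $\mc E=\int\big(\frac12|\Lambda|^2+F(\rho)\big)$ and $\int\rho q^2$ do not exceed their initial values.
\end{enumerate}
The solution is \emph{global} if this holds for every $T>0$.
\end{defi}

\begin{thm}\label{th:global}
Assume that
\[
\inf\rho_0>0,\qquad\sqrt{\rho_0}\in H^1(\T^2),\qquad\sqrt{\rho_0}\,u_0\in L^2(\T^2),\qquad q_0\in L^\infty(\T^2).
\]
Then system \eqref{eq:odd} has a global finite energy solution with the following properties.
\begin{enumerate}[(i)]
\item One has $\sr\in (C\cap L^\infty)(\R_+;H^1)$, $\Lambda\in C(\R_+;L^2)$ and $\|q\|_{L^\infty}\leq\|q_0\|_{L^\infty}$. Moreover, $\rho\in L^p_{\rm loc}(\R_+;L^\infty)$ for every $p<\infty$.
\item The energy is conserved: $\mc E(t)=\mc E(0)$ for all $t\geq0$.
\item If in addition $\rho_0\in H^2$ and $u_0\in H^1$, then $\rho$ is continuous on $\R_+\times\T^2$, and
\[
\rho\in L^\infty_{\rm loc}(\R_+;H^2),\qquad m\in L^\infty_{\rm loc}(\R_+;H^1).
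\]
\end{enumerate}
\end{thm}

Every smooth datum with positive density satisfies all these assumptions. For such data we can say more.

\begin{thm}\label{th:classical}
Let $\rho_0>0$ and $u_0$ be smooth. Let $(\rho,\Lambda,q)$ be the solution constructed in Theorem \ref{th:global}, and set
\[
T^*=\sup\big\{T\geq0\ \big|\ \rho>0\text{ on }[0,T]\times\T^2\big\}\in\,]0,+\infty].
\]
\begin{enumerate}[(i)]
\item The pair $(\rho,u)$, with $u=m/\rho$, is smooth on $[0,T^*[\,\times\T^2$. On this set, it coincides with every finite energy solution having the same datum.
\item The time $T^*$ is the lifespan of the classical solution with positive density. If $T^*<+\infty$, then
\[
\lim_{t\to T^*}\ \min_{\T^2}\rho(t)=0,\qquad\text{while}\qquad\sup_{t<T^*}\Big(\|\rho(t)\|_{H^2}+\|\rho u(t)\|_{H^1}\Big)<+\infty .
\]
\item For $\gamma=2$ and $f_0=0$, there are smooth data for which $T^*<+\infty$.
\end{enumerate}
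\end{thm}

\section{\textsl{A priori} estimates}\label{s:apriori}

In this section, $(\phi,q,A,\alpha)$ is a smooth solution of \eqref{eq:S} on $[0,T]\times\T^2$. Constants may depend on $\kappa$, $\gamma$, $f_0$, on an upper bound for $T$ and on an upper bound for
\[
\|\phi_0\|_{H^1}+\|q_0\|_{L^\infty}+|a_0| .
\]
They \emph{never depend on $\veps$}. Further dependences will be indicated.

\subsection{Bounds at the energy level}

\begin{prop}\label{p:H1}
The norms $\|\psi\|$, $\|D\phi\|$ and $\|\sr\|_{H^1}$ are bounded by a constant independent of $T$. Moreover, for every $p<\infty$,
\[
\|\phi\|_{L^\infty_T(H^1)}+\|A\|_{L^\infty_T(W^{1,4})}+\|\pa_tA\|_{L^\infty_T(L^{3/2})}+\|\alpha\|_{L^\infty_T(L^4)}+\|\phi\|_{L^p_T(L^\infty)}\leq C_p .
\]
\end{prop}

\begin{proof}
By Lemma \ref{l:id}, $\|\psi\|$, $\int\rho$, $\int\rho^\gamma$ and $\|q\|_{L^\infty}$ are bounded. From \eqref{eq:comm} and \eqref{eq:polar},
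\[
\|\nabla\sr\|^2\leq\|D\phi\|^2=\|\psi\|^2+\int B\rho\leq C+C\int\rho^2 .
\]
If $\gamma\geq2$, the right-hand side is bounded. If $1<\gamma<2$, inequality \eqref{eq:GN} gives
\[
\int\rho^2\leq C\,\|\sr\|_{H^1}^{4-2\gamma}\int\rho^\gamma,
\]
and this is absorbed because $4-2\gamma<2$. The first claim follows.

Therefore $\phi$ and $B$ are bounded in every $L^p$ with $p<\infty$, and $E$ is bounded in $L^{3/2}$. By \eqref{eq:pot}, $A$ is bounded in $W^{1,4}\subset L^\infty$, $\alpha$ in $W^{1,3/2}\subset L^4$, and $\pa_tA=E+\nabla\alpha$ in $L^{3/2}$. Hence $\phi$ is bounded in $H^1$. Since $\dv A=0$, we have
\begin{equation}\label{eq:Lexp}
\mc L=i\pa_t+\tfrac12\Delta+iA\cdot\nabla-\big(\alpha+\tfrac12|A|^2-\tfrac12B\big).
\end{equation}
Thus $\|(i\pa_t+\frac12\Delta)g\|\leq\|\mc Lg\|+C\|g\|_{H^1}$. By Lemma \ref{l:str}, for every interval $I\subset[0,T]$ and every $p<\infty$,
\begin{equation}\label{eq:strL}
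\|g\|_{L^p(I;L^\infty)}\leq C_p\big(\|g\|_{L^\infty(I;H^1)}+\|\mc Lg\|_{L^\infty(I;L^2)}\big).
\end{equation}
We apply this to $g=\phi$, for which $\mc L\phi=h(r)\phi$ is bounded in $L^2$.
\end{proof}

We will use repeatedly that $A\phi$ is bounded in $H^1$. We also record the formula
\begin{equation}\label{eq:b}
D_-\big(h(r)\phi\big)=b_1\psi+b_2\ol{D_+\phi},\qquad b_1=h(r)+\rho h'(r),\qquad b_2=h'(r)\phi^2 .
\end{equation}
The $b_j$ are continuous functions of $(\phi,\veps)\in\mathbb C\times[0,1]$, and $|b_j|\leq C(1+|\phi|^{2\gamma-2})$. In particular they are bounded in $L^2_T(L^\infty)$, and $G$ is bounded in $L^2_T(L^2)$.

\subsection{High frequency analysis}

Let $\mc U(t,s)$ be the propagator of the linear equation $\mc Lg=0$. By \eqref{eq:key}, it is unitary on $L^2$. The potential $B$ in \eqref{eq:Lexp} has no regularity which is uniform in $\veps$, but the following bound holds nevertheless.

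\begin{prop}\label{p:lin}
For $0\leq s\leq t\leq T$, one has $\|\mc U(t,s)g\|_{H^1}\leq C\|g\|_{H^1}$.
\end{prop}

\begin{proof}
Let $g$ be a smooth solution of $\mc Lg=0$ on $I=[s,s+\tau]$. Since $B$ is real, \eqref{eq:key} gives
\[
\ddt\|D_-g\|\leq\|E_-g\|\leq C\|\phi\|_{L^\infty}\|g\|_{L^\infty}.
\]
The norm $\|g\|+\|D_-g\|$ is equivalent to $\|g\|_{H^1}$, because $A$ is bounded. By H\"older's inequality in time and \eqref{eq:strL} with $p=4$,
\[
\|g\|_{L^\infty(I;H^1)}\leq C\|g(s)\|_{H^1}+C\tau^{1/2}\|g\|_{L^\infty(I;H^1)} .
\]
We fix $\tau$ so that $C\tau^{1/2}\leq1/2$, and iterate.
\end{proof}

Let $\Pi_N$ be the orthogonal projection onto the Fourier modes $|k|>N$. Writing $g=\Pi_Mg+(1-\Pi_M)g$, we deduce that
\begin{equation}\label{eq:tail}
\|\Pi_N\,\mc U(t,s)g\|\leq\|\Pi_Mg\|+C\,\frac MN\,\|g\|\qquad\text{for all }M,N\geq1 .
\end{equation}

\subsection{The second order estimate}

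The next estimate requires no lower bound for the density.

\begin{prop}\label{p:H2}
One has $\|\phi\|_{L^\infty_T(H^2)}+\|\psi\|_{L^\infty_T(H^1)}\leq C$, where $C$ also depends on $\|\phi_0\|_{H^2}$.
\end{prop}

\begin{proof}
Set $X=1+\|\psi\|_{H^1}$ and $h=h(r)$. From $\pa_-\phi=\psi-iA_-\phi$ and $iD_t\phi=h\phi-\frac12D_+\psi$, we get
\[
\|\phi\|_{H^2}+\|D\phi\|_{H^1}+\|D_t\phi\|\leq CX .
\]
Then \eqref{eq:GN} gives $\|\psi\|_{L^4}^2+\|D\phi\|_{L^4}^2\leq CX$.

We use \eqref{eq:key} with $g=\psi$, and then the relation $D_+D_-\psi=2(G-iD_t\psi)$:
\begin{align*}
\frac12\ddt\|D_-\psi\|^2&=-\im\langle G,D_+D_-\psi\rangle-\im\langle E_-\psi,D_-\psi\rangle\\
&=-2\re\langle G,D_t\psi\rangle-\im\langle E_-\psi,D_-\psi\rangle .
\end{align*}
We integrate the first term by parts in time. Define
\[
\mc F=\tfrac12\|D_-\psi\|^2+\int\lambda|\psi|^2+2\re\langle D_-(h\phi),\psi\rangle .
\]
The last term equals $-2\re\langle h\phi,D_+\psi\rangle=O(X)$, so $\mc F+C$ is comparable to $X^2$ if $C$ is large. By \eqref{eq:comm}, $D_tD_-(h\phi)=D_-D_t(h\phi)+iq\rho h\psi$, and the last summand has zero real scalar product with $\psi$. Therefore
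\[
\ddt\mc F=-\im\langle E_-\psi,D_-\psi\rangle-2\re\langle D_t(h\phi),D_+\psi\rangle+\int\veps\,\pa_tq\,|\psi|^2 .
\]
The first term is at most $C\|\phi\|_{L^\infty}\|\psi\|_{L^4}^2X\leq C\|\phi\|_{L^\infty}X^2$. For the second one, we use $|D_t(h\phi)|\leq Cr^{\gamma-1}|D_t\phi|$. By the transport equation, the third one equals $\int q\dv\big(\frac\veps r\,m|\psi|^2\big)$. Now $\veps/r\leq1$, $\veps\rho/r^2\leq1$ and $|\nabla m|\leq C(|D\phi||\psi|+|\phi||D\psi|)$, so that
\[
\Big|\dv\Big(\frac\veps r\,m|\psi|^2\Big)\Big|\leq C\big(|\phi||\psi|^2|D\psi|+|\psi|^3|D\phi|\big).
\]
Altogether,
\[
\ddt\mc F\leq C\big(1+\|\phi\|_{L^\infty}+\|\phi\|_{L^\infty}^{2\gamma-2}\big)X^2 .
\]
The coefficient is bounded in $L^1([0,T])$ by Proposition \ref{p:H1}, and Gr\"onwall's lemma concludes the proof.
\end{proof}

\subsection{Higher regularity away from vacuum}

\begin{prop}\label{p:Hk}
Assume that $r\geq c>0$ on $[0,T]\times\T^2$, and let $k\geq3$ be an integer. Then
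\[
\|\phi\|_{L^\infty_T(H^{k+1})}+\|\psi\|_{L^\infty_T(H^k)}+\|q\|_{L^\infty_T(H^k)}\leq C,
\]
where $C$ also depends on $c$, $k$, $\|\phi_0\|_{H^{k+1}}$ and $\|q_0\|_{H^k}$.
\end{prop}

\begin{proof}
By Proposition \ref{p:H2}, $\phi$ is bounded in $H^2\subset L^\infty$ and $\psi$ in $H^1$. Since $r\geq c$, the quantities $1/r$, $b_1$ and $b_2$ are smooth functions of $\phi$, with bounds independent of $\veps$. Set $\mc S=i\pa_t+\frac12\Delta+iA\cdot\nabla$. By \eqref{eq:Lexp} and \eqref{eq:b}, equation \eqref{eq:psi} reads
\begin{equation}\label{eq:Spsi}
\mc S\psi=q\Gamma+H,\qquad\Gamma=\Big(\veps-\frac r2\Big)\psi,\qquad H=\Big(\alpha+\frac{|A|^2-f_0}2+b_1\Big)\psi+b_2\ol{D_+\phi}.
\end{equation}
The aim of the first two steps is a Lipschitz bound for $w$ which uses only $\|q\|_{L^\infty}$.

\paragraph*{Step 1: the $H^2$ norm of $\psi$.}
Set $X_2=1+\|\psi\|_{H^2}$, and let $p<\infty$ be arbitrary. The following bounds hold at each time.
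\begin{itemize}
\item $\phi$, $q$, $A$, $\alpha$ are $O(1)$ in $L^\infty$, and $\nabla\phi$, $\psi$, $m$, $w$, $\pa_tA$, $\Gamma$, $H$ are $O(1)$ in $L^p$. Here we use \eqref{eq:pot} and the fact that $E$ is now bounded in $L^p$.
\item By \eqref{eq:Spsi}, $X_2$ is comparable to $1+\|\pa_t\psi\|$.
\item $\|\pa_t\phi\|_{H^1}\leq CX_2$, because $\|\pa_t\phi\|\leq C$ and $\pa_-\pa_t\phi=\pa_t\psi-i\pa_t(A_-\phi)$.
\item Hence $\pa_t\phi$, $\nabla\psi$, $\nabla m$, $\nabla w$, $\nabla\Gamma$ are $O(X_2)$ in $L^p$, while $\pa_tm$, $\pa_tw$, $\pa_t\Gamma$, $\pa_tD_+\phi$ are $O(X_2)$ in $L^2$.
\end{itemize}
For any smooth $g$, the transport equation gives
\[
\pa_t(qg)=-\dv(qwg)+q\big(\pa_tg+\dv(wg)\big).
\]
By the Calder\'on--Zygmund and Sobolev inequalities, it follows that
\begin{equation}\label{eq:dtq}
\|\nabla\Delta^{-1}\pa_t(qg)\|_{L^4}\leq C\big(\|wg\|_{L^4}+\|\pa_tg+\dv(wg)\|_{L^{3/2}}\big).
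\end{equation}
Taking $g=m_j$, we find $\|\pa_t\alpha\|_{L^4}\leq CX_2$, and therefore $\|\pa_tH\|\leq CX_2$. Next, define
\[
\Theta=2\Delta^{-1}\dv(qw\Gamma),\qquad\eta=\pa_t\psi+\Theta .
\]
Then $\|\Theta\|_{W^{1,4}}\leq C$, and \eqref{eq:dtq} with $g=w_j\Gamma$ gives $\|\pa_t\Theta\|\leq CX_2$.

We now differentiate \eqref{eq:Spsi} in time. The only term containing a derivative of $q$ is
\[
\Gamma\pa_tq=-\dv(qw\Gamma)+q\dv(w\Gamma),
\]
and its first part is cancelled by $\frac12\Delta\Theta$. We obtain
\[
\mc S\eta=q\dv(w\Gamma)+q\,\pa_t\Gamma+\pa_tH-i\pa_tA\cdot\nabla\psi+i\pa_t\Theta+iA\cdot\nabla\Theta .
\]
Each term on the right is $O(X_2)$ in $L^2$, and $X_2\leq C(1+\|\eta\|)$. As $\dv A=0$, we have $\ddt\|\eta\|\leq\|\mc S\eta\|$. Thus $X_2$, $\|\eta\|$ and $\|\mc S\eta\|$ are bounded on $[0,T]$.

\paragraph*{Step 2: the Lipschitz norms.}
The field $g=\nabla\Delta^{-1}\eta$ is bounded in $L^\infty_T(H^1)$, and
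\[
\big(i\pa_t+\tfrac12\Delta\big)g=\nabla\Delta^{-1}\big(\mc S\eta-i\dv(A\eta)\big)
\]
is bounded in $L^\infty_T(L^2)$. By Lemma \ref{l:str}, $g$ is bounded in $L^4_T(L^\infty)$. By \eqref{eq:Spsi} and Step 1, $\Delta\psi+2i\eta$ is bounded in $L^\infty_T(L^4)$, so $\nabla\psi+2ig$ is bounded in $L^\infty_T(W^{1,4})$. We conclude that $\|\nabla\psi\|_{L^4_T(L^\infty)}\leq C$.

Next, $\pa_-\phi=\psi-iA_-\phi$ is bounded in $W^{1,4}$, so $\nabla\phi$ is bounded in $L^\infty$. Hence $\|\nabla w\|_{L^\infty}\leq C(1+\|\nabla\psi\|_{L^\infty})$, and the transport equation gives $\|\nabla q\|_{L^\infty}\leq C$. Finally $B$ is bounded in $W^{1,\infty}$, so $\|\nabla A\|_{L^\infty}\leq C$.

\paragraph*{Step 3: closing the estimates.}
Set $Y_k=1+\|\psi\|_{H^k}+\|q\|_{H^k}$. By the tame estimates recalled in the appendix,
\[
\|A\|_{H^k}\leq C\big(Y_k+\|\phi\|_{H^k}\big),\qquad\|\phi\|_{H^{k+1}}\leq C\big(Y_k+\|A\|_{H^k}+\|\phi\|_{H^k}\big).
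\]
By interpolation, $\|\phi\|_{H^{k+1}}\leq CY_k$. It follows that $A$, $\alpha$, $w$ and $q\Gamma+H$ are $O(Y_k)$ in $H^k$. We perform $H^k$ energy estimates on \eqref{eq:Spsi} and on the transport equation. Using \eqref{eq:commut} and Step 2, we find
\[
\ddt Y_k\leq C\big(1+\|\nabla\psi\|_{L^\infty}\big)Y_k .
\]
Gr\"onwall's lemma gives the result.
\end{proof}

\section{Proof of the main results}\label{s:proofs}

\subsection{Proof of existence}

\subsubsection{The regularised system}

\begin{lemma}\label{l:reg}
For every $\veps\in\,]0,1]$ and every smooth datum, system \eqref{eq:S} has a smooth solution on $\R_+\times\T^2$.
\end{lemma}

\begin{proof}
Here the constants may depend on $\veps$. We construct a local solution by iteration. Let $(r,m)$ be a smooth pair such that
\[
r\geq\veps,\qquad r(0)=|\phi_0|^2+\veps,\qquad\pa_tr+\dv m=0 .
\]
The first such pair is $(|\phi_0|^2+\veps,0)$. Let $q$ be transported by $m/r$ from $q_0$. Set $B=qr-f_0$ and $E=-qm^\perp$, and define $A$, $\alpha$ by \eqref{eq:pot}. We have $\pa_tB=-\dv(qm)=\curl E$. Hence $B$ has zero mean, $\curl A=B$ and $\pa_tA-\nabla\alpha=E$. In particular, $\pa_tA$ is the divergence-free part of $E$.

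We then solve the linear equation $\mc L\phi=h(r)\phi$ with datum $\phi_0$. By \eqref{eq:key}, the function $\psi=D_-\phi$ satisfies
\begin{equation}\label{eq:iter}
\mc L\psi=D_-(h(r)\phi)+B\psi-E_-\phi .
\end{equation}
The next pair is defined by $\tilde r=|\phi|^2+\veps$ and $\tilde m_-=-i\ol\phi\psi$. By \eqref{eq:aux}, it satisfies the same three conditions as $(r,m)$.

This scheme loses no derivative. Set
\[
\mc N_k=\|r\|_{H^{k+1}}+\|m\|_{H^k},\qquad\mc Y_k=\|q\|_{H^k}+\|A\|_{H^k}+\|\phi\|_{H^k}+\|\psi\|_{H^k}.
\]
The relation $\pa_-\phi=\psi-iA_-\phi$ bounds $\|\phi\|_{H^4}$, and hence $\tilde{\mc N}_3$, by an increasing function $\Phi(\mc Y_3)$. Choose $R\geq\Phi(\mc Y_3(0)+1)$ which also bounds the first pair. If $\mc N_3\leq R$, energy estimates for $q$, $A$, $\phi$ and \eqref{eq:iter} give $\ddt\mc Y_3\leq C(R,\mc Y_3)$. So there is a time $\tau>0$, depending only on $\veps$ and on a bound for $\|\phi_0\|_{H^4}+\|q_0\|_{H^3}+|a_0|$, such that all the iterates satisfy $\mc Y_3\leq\mc Y_3(0)+1$ and $\mc N_3\leq R$ on $[0,\tau]$. For $k>3$, the tame estimates give
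\[
\ddt\mc Y_k\leq C_k(1+\mc Y_k+\mc N_k),\qquad\tilde{\mc N}_k\leq C_k(1+\mc Y_k).
\]
Thus all Sobolev norms of the iterates are bounded on the same interval.

Consider two iterates, denote differences by $\delta$, and set $\mu=\sup_{[0,\tau]}(\|\delta r\|_{H^1}+\|\delta m\|)$. Estimates in $L^2$ give, successively,
\[
\|\delta q\|\leq C\tau\mu,\qquad\|(\delta B,\delta E,\delta\alpha)\|\leq C\mu,\qquad\|(\delta A,\delta\phi,\delta\psi)\|\leq C\tau\mu .
\]
Hence $\|\delta\phi\|_{H^1}\leq C\tau\mu$ and $\tilde\mu\leq C\tau\mu$. After reducing $\tau$, the iterates converge to a smooth solution of \eqref{eq:S}. Since $r\geq\veps$, Propositions \ref{p:H1} and \ref{p:Hk} with $c=\veps$ show that this solution can be continued for all times.
\end{proof}

\subsubsection{Approximation of the datum}

Let $(\rho_0,u_0)$ be as in Theorem \ref{th:global}. The field $V_0=u_0-\frac12\nabla^\perp\log\rho_0$ belongs to $L^2$, and so does $\sqrt{\rho_0}\,V_0$. Let $a_0$ be the mean value of $V_0$. Since $\curl V_0=q_0\rho_0-f_0\in L^4$, we can write
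\[
V_0=\nabla\theta_0+A^{\rm in},\qquad\theta_0\in H^1,\qquad A^{\rm in}=a_0+\nabla^\perp\Delta^{-1}(q_0\rho_0-f_0)\in W^{1,4}.
\]
Set $\phi_0=\sqrt{\rho_0}\,e^{i\theta_0}$. Then $(\nabla+iA^{\rm in})\phi_0=e^{i\theta_0}(\nabla\sqrt{\rho_0}+i\sqrt{\rho_0}\,V_0)$. Thus $\phi_0\in H^1$, and \eqref{eq:mad} gives back $\rho_0$ and $\sqrt{\rho_0}\,u_0$. If $\rho_0\in H^2$ and $u_0\in H^1$, then $\phi_0\in H^2$. If the datum is smooth, so are $\phi_0$ and $q_0$.

Take $\veps_n\to0$, and mollify $\phi_0$ and $q_0$. Add to the mollification of $q_0$ the constant, tending to zero, for which $q_0^n(|\phi_0^n|^2+\veps_n)-f_0$ has zero mean. Let $(\phi^n,q^n,A^n,\alpha^n)$ be the solution given by Lemma \ref{l:reg} for the datum $(\phi_0^n,q_0^n,a_0)$. Propositions \ref{p:H1} and \ref{p:lin} apply to it uniformly in $n$.

\subsubsection{Compactness in the energy space}

\begin{lemma}\label{l:comp}
For every $T>0$, the sequence $(\phi^n)$ is relatively compact in $C([0,T];H^1)$.
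\end{lemma}

\begin{proof}
For $I\subset[0,T]$, define
\[
\beta(I)=\lim_{N\to\infty}\ \limsup_{n\to\infty}\ \sup_{t\in I}\|\Pi_N\nabla\phi^n(t)\|<+\infty .
\]
By \eqref{eq:Lexp}, $\pa_t\phi^n$ is bounded in $L^\infty_T(H^{-1})$. By the Ascoli theorem, it is therefore enough to show that $\beta([0,T])=0$. We know that $\beta(\{0\})=0$. Also, since $A^n\phi^n$ is bounded in $H^1$,
\begin{equation}\label{eq:equiv}
\|\Pi_ND_\pm\phi^n\|=\|\Pi_N\nabla\phi^n\|+O(1/N).
\end{equation}

Let $I=[t_0,t_0+\tau]$ with $\beta(\{t_0\})=0$. Duhamel's formula for \eqref{eq:psi} and estimate \eqref{eq:tail} give, for $t\in I$,
\begin{equation}\label{eq:duh}
\|\Pi_N\psi^n(t)\|\leq\|\Pi_M\psi^n(t_0)\|+\int_I\|\Pi_MG^n(s)\|\,{\rm d}s+C\,\frac MN .
\end{equation}
By \eqref{eq:b},
\[
G^n=(b_1^n-f_0)D_-\phi^n+b_2^n\,\ol{D_+\phi^n}+\veps_nq^n\psi^n .
\]
We split $D_\pm\phi^n=\Pi_LD_\pm\phi^n+(1-\Pi_L)D_\pm\phi^n$. As $n$ and $s$ vary, $\phi^n(s)$ stays in a compact subset of every $L^p$ with $p<\infty$, so $b_j^n(s)$ stays in a compact subset of $L^2$. For fixed $L$, the functions $(1-\Pi_L)D_\pm\phi^n(s)$ stay in a bounded set of trigonometric polynomials of bounded degree. The corresponding products thus stay in a compact subset of $L^2$. It follows that
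\[
\|\Pi_MG^n\|\leq\big(\|b_1^n-f_0\|_{L^\infty}+\|b_2^n\|_{L^\infty}\big)\Big(\|\Pi_L\nabla\phi^n\|+\frac CL\Big)+\zeta_L(M)+C\veps_n ,
\]
where $\zeta_L(M)$ does not depend on $n$ or $s$, and tends to $0$ as $M\to\infty$.

We insert this into \eqref{eq:duh}, and recall that the $b_j^n$ are bounded in $L^2_T(L^\infty)$. Letting $n$, $N$, $M$ and $L$ tend to infinity in this order, and using \eqref{eq:equiv}, we obtain
\[
\beta(I)\leq C\tau^{1/2}\beta(I).
\]
The constant does not depend on $t_0$. So $\beta(I)=0$ for a fixed small $\tau$, and finitely many steps cover $[0,T]$.
\end{proof}

\subsubsection{Passage to the limit}

By Proposition \ref{p:H1}, $(A^n)$ is relatively compact in $C([0,T]\times\T^2)$. By Lemma \ref{l:comp} and a diagonal extraction, we may assume that, for every $T>0$,
\[
\phi^n\to\phi\ \text{ in }C([0,T];H^1),\qquad A^n\to A\ \text{ uniformly},\qquad q^n\overset{*}{\rightharpoonup}q\ \text{ in }L^\infty .
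\]
Define $\rho$ and $\Lambda$ from $(\phi,A)$ by \eqref{eq:mad}. By Lemma \ref{l:polar},
\[
\sqrt{\rho^n}\to\sr\ \text{ in }C([0,T];H^1),\qquad\Lambda^n\to\Lambda\ \text{ in }C([0,T];L^2).
\]
In particular, $r^n\to\rho$ in $C([0,T];L^p)$ for every $p<\infty$, and $m^n\to m$ in $C([0,T];L^{3/2})$.

The distributional identities of Lemma \ref{l:id} are linear in $q^n$, and all the other factors converge strongly. So they pass to the limit and give \eqref{eq:weak} and \eqref{eq:pv}, with the right initial values. The conservation of energy passes to the limit at every time. Since $\int r^n(q^n)^2$ is constant and converges to $\int\rho_0q_0^2$, weak lower semicontinuity gives $\int\rho q^2\leq\int\rho_0q_0^2$ for almost every $t$. The bounds in (i) follow from Proposition \ref{p:H1}.

Under the assumptions of (iii), Proposition \ref{p:H2} bounds $\phi^n$ in $L^\infty_T(H^2)$ and $\psi^n$ in $L^\infty_T(H^1)$. This gives the stated regularity of $\rho=|\phi|^2$ and $m_-=-i\ol\phi\psi$. By interpolation,
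\begin{equation}\label{eq:unif}
\phi^n\to\phi\quad\text{uniformly on }[0,T]\times\T^2 ,
\end{equation}
so $\rho$ is continuous. Theorem \ref{th:global} is proved. \qed

\medbreak
The lower bound on $\rho_0$ served only to construct $\phi_0$. The same proof applies to any datum, with or without vacuum, which comes from a triplet $(\phi_0,q_0,a_0)\in H^1\times L^\infty\times\R^2$ such that $\phi_0\not\equiv0$ and $q_0|\phi_0|^2-f_0$ has zero mean.

\subsection{Stability and uniqueness}

The next result holds for all the solutions of Definition \ref{d:weak}, whether or not they come from a wave function.

\begin{prop}\label{p:ws}
Let $(R,U)$ be a smooth solution of \eqref{eq:odd} on $[0,T]\times\T^2$, with $R>0$ and with potential vorticity $Q$. Let $(\rho,\Lambda,q)$ be a finite energy solution with the same datum. Then $(\rho,\Lambda,q)=(R,\sqrt R\,U,Q)$ almost everywhere.
\end{prop}

\begin{proof}
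Set $F(\rho|R)=F(\rho)-F(R)-h(R)(\rho-R)$ and
\[
Z=\Lambda-\sr\,U,\qquad Y=\nabla\sr-\tfrac12\sr\,\nabla\log R,\qquad
\mc H=\int\Big(\tfrac12|Z|^2+F(\rho|R)+\rho(q-Q)^2\Big).
\]
The constants below depend on the two solutions.

\paragraph*{Step 1: the relative energy inequality.}
We expand $\mc H$ as
\[
\mc H=\mc E+\int\rho q^2-\int m\cdot U-2\int\rho qQ+\int\rho\Big(\tfrac12|U|^2-h(R)+Q^2\Big)+\int P(R).
\]
For the first two terms we use condition (b) of Definition \ref{d:weak}. For the next three we use \eqref{eq:weak}, with the smooth test functions displayed. With $\mathbb M=\mc O(\nabla U)$, the smooth solution satisfies $\pa_tQ+U\cdot\nabla Q=0$ and
\[
\pa_tU+U\cdot\nabla U+\nabla h(R)+f_0U^\perp=-\tfrac12\big(\dv\mathbb M+\mathbb M\nabla\log R\big).
\]
The Coriolis terms cancel, and the terms without odd viscosity combine as for the Euler equations. For almost every $t$, we get
\[
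\mc H(t)\leq\int_0^t\Big(\mc J-\int\big[Z\otimes Z:\nabla U+(\gamma-1)F(\rho|R)\dv U+2\sr\,(q-Q)Z\cdot\nabla Q\big]\Big){\rm d}s ,
\]
where the odd terms are
\[
\mc J=\frac12\int\sr\,Z\cdot\big(\dv\mathbb M+\mathbb M\nabla\log R\big)-\frac12\int\mc O(\mathbb G):\nabla U .
\]
The last integral is a pairing of distributions. Now $\mathbb G_{jk}=\rho\,\pa_jU_k+\pa_j(\sr Z_k)-2Z_k\pa_j\sr$. By the skew-symmetry of $\mc O$, which also gives $\mathbb M:\nabla U=0$,
\[
\int\mc O(\mathbb G):\nabla U=-\int\mathbb G:\mathbb M=\int\sr\,Z\cdot\dv\mathbb M+2\int\mathbb M:(\nabla\sr\otimes Z).
\]
Hence $\mc J=-\int\mathbb M:(Y\otimes Z)$, and
\begin{equation}\label{eq:rel}
\mc H(t)\leq C\int_0^t\big(\mc H+\|Y\|^2\big)\,{\rm d}s .
\end{equation}

\paragraph*{Step 2: control of $Y$.}
We subtract from \eqref{eq:pv} the identity $\curl U-\frac12\Delta\log R=QR-f_0$ multiplied by $\rho$. This gives
\[
\curl(\sr Z)-2Z\cdot\nabla^\perp\sr-\dv(\sr\,Y)+2Y\cdot\nabla\sr=\rho\,(q\rho-QR).
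\]
We test this relation against $1/R$. Since $\int q\rho=\int q_0\rho_0=\int QR$, we obtain, for almost every $t$,
\[
2\int\frac{|Y|^2-Z\cdot Y^\perp}{R}=\int\Big(\frac\rho R-1\Big)(q\rho-QR).
\]
Set $e=\sqrt{\rho/R}-1$. Writing $q\rho-QR=\rho(q-Q)+Q(\rho-R)$, we bound the last integrand by $C\big(\rho(q-Q)^2+e^2+e^6\big)$. As $e\in L^\infty_T(H^1)$, inequality \eqref{eq:GN} gives $\int e^6\leq C\int e^2$. Finally $e^2\leq CF(\rho|R)$, because $R$ stays in a compact subset of $]0,+\infty[$. Therefore $\|Y\|^2\leq C\mc H$. By \eqref{eq:rel} and Gr\"onwall's lemma, $\mc H=0$.
\end{proof}

\subsection{The lifespan of classical solutions}

We now prove Theorem \ref{th:classical}. The time $T^*$ is positive because $\rho$ is continuous. Let $T<T^*$. By \eqref{eq:unif}, there is $c>0$ such that $r^n\geq c$ on $[0,T]\times\T^2$ for all large $n$. By Proposition \ref{p:Hk}, the functions $\phi$, $\psi$ and $q$ belong to $L^\infty_T(H^k)$ for every $k$. So do $\rho$ and $u=m/\rho$, and the equations give their smoothness in time. Together with Proposition \ref{p:ws}, this proves (i).

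By the same proposition, any smooth solution with positive density on an interval $[0,T]$ coincides with ours, so $T<T^*$. Hence $T^*$ is the lifespan of the classical solution. If it is finite, then $\min\rho(T^*)=0$ by continuity, and the bounds in (ii) follow from Theorem \ref{th:global}(iii).

For (iii), we use a time reversal argument, as Audiard did for the Euler--Korteweg system \cite{Aud}. Let $\gamma=2$ and $f_0=0$. Let $\phi$ be the smooth solution, for small $|t|$, of
\[
i\pa_t\phi+\tfrac12\Delta\phi=2\kappa|\phi|^2\phi,\qquad\phi(0)=\phi_*=2-\cos x_1-\cos x_2 .
\]
The function $\phi_*$ is positive except at the origin, where $\frac12\Delta\phi_*=1$. Uniformly in $x$,
\[
\phi(t)=\phi_*+it\big(\tfrac12\Delta\phi_*-2\kappa\phi_*^3\big)+O(t^2).
\]
For small $|t|$, we thus have $|\im\phi|\geq|t|/2$ on a fixed neighbourhood of the origin, and $\re\phi>0$ outside it. So $\phi$ has no zero for $t\in[-t_0,0[\,$, for some $t_0>0$. The computations of Lemma \ref{l:id}, with $\veps=q=\alpha=0$ and $A=0$, show that \eqref{eq:mad} defines a smooth solution of \eqref{eq:odd} on this interval. Its density at the origin tends to zero as $t\to0$. Taking its value at $t=-t_0$ as the datum, we get $T^*=t_0$. \qed

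\appendix
\section{Appendix -- Some tools from Fourier analysis}

We have used the Gagliardo--Nirenberg inequality on $\T^2$,
\begin{equation}\label{eq:GN}
\|g\|_{L^p}\leq C\,\|g\|_{L^s}^{s/p}\,\|g\|_{H^1}^{1-s/p},\qquad 2\leq s\leq p<\infty .
\end{equation}
We have also used the classical tame estimates (see \cite[Chapter 2]{Majda}), namely
\[
\|g_1g_2\|_{H^k}\leq C\big(\|g_1\|_{L^\infty}\|g_2\|_{H^k}+\|g_1\|_{H^k}\|g_2\|_{L^\infty}\big),\qquad
\|\Phi(g)\|_{H^k}\leq C\big(\Phi,\|g\|_{L^\infty}\big)\big(1+\|g\|_{H^k}\big)
\]
for smooth $\Phi$, and, for any derivative $\pa^\ell$ of order at most $k$,
\begin{equation}\label{eq:commut}
\big\|[\pa^\ell,z\cdot\nabla]g\big\|\leq C\big(\|\nabla z\|_{L^\infty}\|g\|_{H^k}+\|z\|_{H^k}\|\nabla g\|_{L^\infty}\big).
\end{equation}

The only dispersive input is the following estimate of Burq, G\'erard and Tzvetkov \cite[Proposition 2.9]{BGT}. Let $\chi\in C_0^\infty(\R)$, $2<p<\infty$ and $\frac1p+\frac1s=\frac12$. There are $c_0,C>0$ such that, for all $N\geq1$ and all intervals $J$ of length at most $c_0/N$,
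\begin{equation}\label{eq:BGT}
\big\|e^{it\Delta/2}\chi(N^{-2}\Delta)g\big\|_{L^p(J;L^s(\T^2))}\leq C\|g\| .
\end{equation}
We use it through a standard consequence.

\begin{lemma}\label{l:str}
Let $1\leq p<\infty$ and $T>0$. There is $C=C(p,T)$ such that, for every interval $I\subset[0,T]$ and every smooth function $g$,
\[
\|g\|_{L^p(I;L^\infty)}\leq C\,\mc K,\qquad\text{where}\qquad
\mc K=\|g\|_{L^\infty(I;H^1)}+\big\|\big(i\pa_t+\tfrac12\Delta\big)g\big\|_{L^\infty(I;L^2)} .
\]
\end{lemma}

\begin{proof}
We may assume that $p>2$. Let $g=\sum_Ng_N$, $N=1,2,4,\dots$, be a smooth Littlewood--Paley decomposition. Split $I$ into $O(N)$ intervals $J$ of length at most $c_0/N$. On each of them, Duhamel's formula and \eqref{eq:BGT} give
\[
\|g_N\|_{L^p(J;L^s)}\leq C\Big(\|g_N\|_{L^\infty(I;L^2)}+|J|\,\big\|\big(i\pa_t+\tfrac12\Delta\big)g\big\|_{L^\infty(I;L^2)}\Big)\leq\frac{C\mc K}N .
\]
Summing over the intervals costs a factor $N^{1/p}$, and Bernstein's inequality from $L^s$ to $L^\infty$ costs $N^{2/s}=N^{1-2/p}$. Hence $\|g_N\|_{L^p(I;L^\infty)}\leq CN^{-1/p}\mc K$, which is summable.
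\end{proof}

\end{document}
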